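\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{Result}{Main Result}
\newtheorem{Prop}{Main Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1}:}

\begin{document}

\title{The critical regularity in Moser's stability theorem\\ for minimal foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
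We study foliations of the torus $\T^{n+1}$ by graphs of minimizers of
\[
\int F(x,u,Du)\,dx,\qquad x\in\R^n,
\]
where $F$ is periodic in $(x,u)$ and strictly convex in $Du$. By a theorem of Moser, a smooth minimal foliation with Diophantine rotation vector survives perturbations of $F$ that are small together with sufficiently many derivatives. We determine how many are needed. For almost every rotation vector, the foliation survives all $C^r$-small perturbations if $r>2+\frac2n$, and can be destroyed by arbitrarily $C^r$-small potentials if $r<2+\frac2n$. For a general Diophantine exponent $\tau$, it survives whenever $r>2+2\tau$. The results apply to foliations of nearly flat tori by minimal hypersurfaces.

\medskip
\noindent{\bf Keywords.} Minimal foliations, Moser--Bangert theory, KAM theory, converse KAM theory, quasi-periodic homogenization
\end{abstract}

\section{Introduction}

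\subsection{Main results}

In 1986, Moser \cite{Mo1} extended Aubry--Mather theory from minimizing curves to minimizing hypersurfaces of a torus. Minimizers with a given rotation vector form either a foliation or a lamination with gaps (see also Bangert \cite{Ba1,Ba2}). The foliations play the role of invariant tori, and in \cite{Mo2} Moser proved the corresponding KAM theorem. For Hamiltonian systems with $d$ degrees of freedom, the regularity which separates persistence from destruction of a torus with typical frequency is known to be $C^{2d}$ \cite{He,Po,Sa,CW}. Our purpose is to find this threshold for minimal foliations with leaves of any dimension $n$.

An \emph{integrand} is a $C^2$ function $F=F(x,u,p)$ on $\T^{n+1}\times\R^n$ with $F_{pp}$ positive definite. A function $u\in C^2(\R^n)$ is \emph{minimal} if
\[
\int_{\R^n}\big[F(x,u+\varphi,Du+D\varphi)-F(x,u,Du)\big]dx\ge0
\]
for all compactly supported Lipschitz functions $\varphi$. It then solves
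\begin{equation}\label{EL}\tag{EL}
E_F[u]:=\dv\big[F_p(x,u,Du)\big]-F_u(x,u,Du)=0 .
\end{equation}
A \emph{minimal foliation with rotation vector} $\alpha\in\R^n$ is a family of minimal functions $u$, called leaves, such that each $u-\alpha\cdot x$ is bounded and the graphs form a $\Z^{n+1}$-invariant partition of $\R^{n+1}$. No transverse regularity is required.

For functions of $(x,\theta)\in\R^n\times\R$ put
\[
\nabla:=D_x+\alpha\,\partial_\theta .
\]
We call $U(x,\theta)$ a \emph{hull function} if $U-\theta$ is $\Z^{n+1}$-periodic, $U$ and $\nabla U$ are of class $C^1$, and $U_\theta>0$. If
\[
\cE_F(U):=\nabla\cdot\big[F_p(x,U,\nabla U)\big]-F_u(x,U,\nabla U)=0,
\]
then the functions $U(x,\alpha\cdot x+s)$, $s\in\R$, form a minimal foliation (Proposition \ref{coord}).

Let $F^*$ be a $C^\infty$ integrand and let $\alpha\in\R^n$. Our assumptions are:
\begin{itemize}
\item[\bf(H1)] {\it Bounded Hessian}: $F^*_{pp}$ is bounded on $\T^{n+1}\times\R^n$;
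\item[\bf(H2)] {\it Smooth foliation}: there is a $C^\infty$ hull function $U^*$ with $\cE_{F^*}(U^*)=0$;
\item[\bf(H3)] {\it Diophantine condition}: there are $\gamma,\tau>0$ such that
\[
|k+j\alpha|\ge\gamma|j|^{-\tau},\qquad k\in\Z^n,\quad j\in\Z\setminus\{0\}.
\]
\end{itemize}
By Dirichlet's theorem, $\tau\ge1/n$. Let $\Omega:=\T^{n+1}\times\{|p|\le\max|\nabla U^*|+2\}$. For non-integer $r$, $C^r$ denotes the H\"older space.

\begin{Result}[\bf Persistence]\label{R1}
Assume (H2) and (H3), and let $r>2+2\tau$. There is $\eps_0>0$ such that the following hold for every integrand $F$ with $\|F-F^*\|_{C^r(\Omega)}\le\eps_0$.
\begin{itemize}
\item[(1)] {\bf Existence}. There is a hull function $U$ with $\cE_F(U)=0$. In particular, $F$ has a minimal foliation with rotation vector $\alpha$.
\item[(2)] {\bf Closeness}. $\|U-U^*\|_{C^1}+\|\nabla U-\nabla U^*\|_{C^1}$ is as small as we wish if $\eps_0$ is small enough.
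\item[(3)] {\bf Regularity}. If $F$ is of class $C^\infty$, then so is $U$. No smallness of the higher derivatives of $F-F^*$ is needed.
\end{itemize}
\end{Result}

For the converse we use one more arithmetic assumption:
\begin{itemize}
\item[\bf(N)] {\it Non-resonant scales}: for each $\eps>0$ there are arbitrarily large $R$ such that
\[
\dist(k\cdot\alpha,\Z)>R^{-n-\eps},\qquad k\in\Z^n,\quad 0<|k|\le R .
\]
\end{itemize}

\begin{Result}[\bf Destruction]\label{R2}
Assume (H1), (H2), (H3) and (N). Let $0\le r<2+\frac2n$ and $L\in(0,\infty)$. If $F^*_{pp}$ is uniformly positive definite, then $L=\infty$ is also allowed.
\begin{itemize}
\item[(1)] {\bf Potentials}. There are $V\in C^\infty(\T^{n+1})$ of arbitrarily small $C^r$ norm such that $F^*+V(x,u)$ has no minimal foliation with rotation vector $\alpha$ whose leaves satisfy $|Du|\le L$.
\item[(2)] {\bf Conformal factors}. If $F^*>0$, the same holds for $(1+V(x,u))F^*$.
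\end{itemize}
\end{Result}

We say that $\alpha$ is of \emph{Roth type} if for every $\tau>1/n$ it satisfies (H3) with some $\gamma>0$. Almost every vector is of Roth type. By Schmidt's theorem \cite{Sc}, so is every algebraic vector with $1,\alpha_1,\dots,\alpha_n$ rationally independent.

\begin{corollary}\label{cor}
Let $\alpha$ be of Roth type.
\begin{itemize}
\item[(1)] Assume (H1), (H2), and that $F^*_{pp}$ is uniformly positive definite. If $r>2+\frac2n$, every integrand sufficiently $C^r$-close to $F^*$ has a minimal foliation with rotation vector $\alpha$. If $r<2+\frac2n$, there are smooth integrands arbitrarily $C^r$-close to $F^*$ which have none.
\item[(2)] If $r>2+\frac2n$, every Riemannian metric on $\T^{n+1}$ sufficiently $C^r$-close to the Euclidean one has a foliation by minimal graphs with rotation vector $\alpha$ and $|Du|\le|\alpha|+1$. If $r<2+\frac2n$ and $L<\infty$, there are smooth conformally flat metrics, arbitrarily $C^r$-close to the Euclidean one, whose area integrand has no minimal foliation with rotation vector $\alpha$ and $|Du|\le L$.
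\end{itemize}
\end{corollary}

\begin{remark}
We comment on the scope of these statements.
\begin{itemize}
\item[(1)] For $n=1$ the exponent is $4$, in agreement with Herman's exponent $3$ for twist maps \cite{He}. For $n\ge2$ the critical exponent was, to our knowledge, unknown. Unlike the Hamiltonian exponent $2d$, it decreases with the dimension.
\item[(2)] We do not decide the endpoint $r=2+\frac2n$. Nor do we claim that $2+2\tau$ is optimal for vectors which are not of Roth type.
\end{itemize}
\end{remark}

\begin{example}
Let $F=\frac12|p|^2+V(x,u)$ and $\alpha_i=2^{i/(n+1)}$, $1\le i\le n$. Equation \eqref{EL} reads
\[
\Delta u=V_u(x,u).
\]
If $n\ge3$, it has a minimal foliation with rotation vector $\alpha$ for every $C^3$-small periodic $V$. If $n=2$, the critical exponent is exactly $3$. Smallness in $C^2$ is not sufficient in any dimension.
\end{example}

Moser's proof \cite{Mo2}, which is related to work of Kozlov \cite{Ko}, rests on $L^2$ estimates and requires smallness in a norm of high order. Chierchia and Falcolini \cite{CF} treated analytic semilinear systems. Recently Nguyen \cite{Ng} extended the stability theorem to arbitrary codimension, in the $C^\infty$ category and with smallness in a fixed finite Sobolev norm. In the opposite direction, Bangert \cite{Ba1} produced gaps by large perturbations, and Feldman and Morfe \cite{FM} used barriers and sliding to study gaps for interfaces in periodic media. We refer to \cite{MR,SW} for destruction by small perturbations in discrete models.

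\subsection{Strategy of the proofs of main results}

Write $\|\cdot\|_l$ for the norm of $C^l(\T^{n+1})$ and $B_\rho$ for the ball of radius $\rho$ about $0$ in $\R^n$. For a function $f$ on $\T^{n+1}$ and $z\in\T^{n+1}$, let
\[
f^z(y):=f\big(z+(y,\alpha\cdot y)\big),\quad y\in\R^n,\qquad\text{so that}\qquad Df^z=(\nabla f)^z .
\]

\subsubsection{Outline of the proof of Main Result \ref{R1}}

As in \cite{Ko,Mo2}, linearization leads to equations $\nabla\cdot(a\nabla\chi)=g$ on $\T^{n+1}$, with $a$ close to
\[
a^*:=(U^*_\theta)^2F^*_{pp}(x,U^*,\nabla U^*).
\]
For $n\ge2$ these cannot be solved by two integrations, and passing from $L^2$ bounds to uniform bounds by Sobolev's inequality costs too many derivatives. We use instead elliptic regularity on large balls in the leaves. The first ingredient is an estimate of Avellaneda--Lin type \cite{AL}. Such estimates are known for almost periodic coefficients \cite{Sh}, and we include a proof of the version we need.

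\begin{Prop}[\bf Decay of oscillation]\label{P1}
Let $0<\eta\le\frac12$. There are $\vartheta\in(0,\frac14)$ and $\omega,\rho_0,C>0$ with the following property. Let $a$ be a smooth symmetric matrix field with $\|a-a^*\|_0\le\omega$, and let $z\in\T^{n+1}$, $\rho\ge\rho_0$. If $v,G,g_0$ are smooth and $\dv(a^zDv)=\dv G+g_0$ on $\overline B_\rho$, then
\[
\osc_{B_{\vartheta\rho}}v\le\vartheta^{1-\eta}\osc_{B_\rho}v+C\big(\rho\sup|G|+\rho^2\sup|g_0|\big).
\]
\end{Prop}

We always take $\omega$ so small that these $a$ are uniformly positive definite. For $N\ge1$ and $g\in C^\infty(\T^{n+1})$ define
\[
[g]_N:=\inf\big\{\|G\|_0+N^\tau\|g_0\|_0\ \big|\ g=\nabla\cdot G+g_0,\ \ G,g_0\text{ smooth on }\T^{n+1}\big\}.
\]
Let $S_N$ be a smooth truncation to frequencies at most $N$ (see Subsection 2.1). The next statement says that, in uniform norms, each integration along the leaves costs $\tau$ derivatives up to an arbitrarily small loss. The idea of bounding a solution by combining large-scale regularity with almost periodicity appears in \cite{Sh,AGK}.

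\begin{Prop}[\bf Linear estimate]\label{P2}
Let $\eta,\omega$ be as in Main Proposition \ref{P1}. Let $a$ be smooth and symmetric, with
\begin{equation}\label{ahyp}
\|a-a^*\|_0\le\omega,\qquad \|a\|_l\le A_lN^l\quad(l\ge0),\qquad \sup_z\|a^z\|_{C^\eta(\R^n)}\le A_0 .
\end{equation}
If $N$ is large and $g$ is smooth with zero mean, then the zero mean solution of $\nabla\cdot(a\nabla\chi)=S_Ng$ satisfies
\[
N^{-\tau}\|\chi\|_l+\|\nabla\chi\|_l\le C_lN^{l+(\tau+5)\eta}[g]_N,\qquad l\ge0 .
\]
The constants $C_l$ and the lower bound on $N$ depend on $a$ only through $(A_l)_{l\ge0}$, and do not depend on $g$.
\end{Prop}

Decreasing $r$ if necessary, we write $r=2+2\tau+\kappa$ with $0<\kappa\le1$. As is customary in finitely differentiable KAM theory \cite{Po,Sa}, we approximate $F$ by smooth functions $F_N$, defined on a set $\Omega'\subset\Omega$ in Subsection 2.1. Put
\[
g_N(U):=U_\theta\,\cE_{F_N}(U),\qquad \|f\|_\nabla:=\|f\|_1+\|\nabla f\|_1 .
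\]
A hull function has \emph{degree at most} $N$ if $U-\theta$ is a trigonometric polynomial with frequencies of norm at most $N$. The symbol $O(N^{-\infty})$ stands for a quantity bounded by $C_bN^{-b}$ for every $b$.

\begin{Prop}[\bf Newton step]\label{P3}
There is $c=c(\tau)$ such that for each sufficiently small $\eta>0$ there are $\omega_1,C>0$ for which the following holds when $N$ is large. Suppose that $\|F-F^*\|_{C^r(\Omega)}\le\omega_1$, and that $U$ is a hull function of degree at most $N$ with
\[
\|U-U^*\|_\nabla\le\omega_1,\qquad \eps:=[g_N(U)]_N\le N^{-1-\tau-\kappa/2}.
\]
Then there is a hull function $U^+$ of degree at most $N^+:=N^{1+2\eta}$ such that
\begin{align*}
\|U^+-U\|_\nabla&\le CN^{c\eta}N^{1+\tau}\eps+O(N^{-\infty}),\\
[g_{N^+}(U^+)]_{N^+}&\le CN^{c\eta}\big(N^{1+\tau}\eps^2+N^\tau\|F_{N^+}-F_N\|_{C^1(\Omega')}\big)+O(N^{-\infty}).
\end{align*}
The constants and the lower bound on $N$ are independent of $F$ and $U$.
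\end{Prop}

\subsubsection{Outline of the proof of Main Result \ref{R2}}

We straighten the unperturbed foliation by the smooth change of variables
\begin{equation}\label{straight}
u=U^*(x,\alpha\cdot x+v).
\end{equation}
In the coordinates $(x,v)$, the group $\Z^{n+1}$ acts by translations through the unimodular lattice
\[
\Gamma:=\{(k,\,j-k\cdot\alpha)\mid k\in\Z^n,\ j\in\Z\}.
\]
Both parts of Main Result \ref{R2} concern $F=F^*+VJ$, with $J=1$ or $J=F^*$. We first show that the leaves of any minimal foliation of $F$ are almost flat, using no information on the derivatives of $V$. For $R,\delta>0$ let
\[
Q:=\{(x,v)\mid |x|\le R,\ |v|\le\delta\},\qquad\sigma:=\delta/R .
\]

\begin{Prop}[\bf Confinement]\label{P4}
There are $\beta\in(0,1)$ and $C,\sigma_0>0$, depending only on $F^*,U^*,\alpha,L$, with the following property. Suppose that $\sigma\le\sigma_0$, $\|V\|_0\le\sigma^2$, and $\Gamma+MQ=\R^{n+1}$ for some $M\ge1$. If $F$ has a minimal foliation with rotation vector $\alpha$ and $|Du|\le L$, then each leaf, written as $v(x)$ by \eqref{straight}, satisfies
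\[
\osc_{B_\rho}v\le CM\delta\,(\rho/R)^\beta,\qquad0<\rho\le R .
\]
\end{Prop}

Consequently some leaf touches a suitable paraboloid from below at an interior point. The paraboloid has to be corrected to take account of the oscillation of $a^*$.

\begin{Prop}[\bf Barrier]\label{P5}
For $0<\delta\le1\le\rho$ there is $b\in C^\infty(\overline B_{2\rho})$ with $b(0)=0$ such that, setting $\hat b(x):=U^*(x,\alpha\cdot x+b(x))$, we have
\[
\Big|b-\frac{\delta|x|^2}{20\rho^2}\Big|\le\frac{C\delta}\rho,\qquad|D^lb|\le C_l\quad(l\ge1),\qquad|E_{F^*}[\hat b]|\le\frac{C\delta}{\rho^2}.
\]
The constants do not depend on $\delta$ or $\rho$.
\end{Prop}

A potential of size $\sigma^2$ which increases steeply across the graph of $b$ rules out such a contact. With $\delta\approx R^{-n}$, its $C^r$ norm is about $\sigma^2\delta^{-r}\approx\delta^{2+2/n-r}$. This explains the critical exponent.

Section 2 fixes notation and collects the standard tools. Section 3 contains the proof of Main Result \ref{R1}, and Section 4 those of Main Result \ref{R2} and Corollary \ref{cor}. The $L^2$ theory of the linear equation is recalled in Appendix A.

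\section{Preliminaries}

\subsection{Settings}

Constants may depend on $n,\alpha,\gamma,\tau,r,F^*,U^*$ without mention.

Fix a smooth even function $s$ on $\R^{n+1}$, supported in the unit ball and equal to $1$ near $0$. Let $S_N$ be the Fourier multiplier $s(\xi/N)$ on $\T^{n+1}$. It commutes with $\nabla$, preserves mean values, and satisfies
\begin{equation}\label{SN}
\|S_Nf\|_l\le C_lN^l\|f\|_0,\qquad\|f-S_Nf\|_l\le C_{l,m}N^{-m}\|f\|_{l+m}.
\end{equation}
We also use Bernstein's inequality $\|f\|_l\le C_lN^l\|f\|_0$ for trigonometric polynomials of degree at most $N$.

Let $\Omega':=\T^{n+1}\times\{|p|\le\max|\nabla U^*|+1\}$. Multiply $F-F^*$ by a cutoff in $p$ which equals $1$ on $\Omega'$ and is supported in the interior of $\Omega$. Convolve the product, at scale $1/N$, with a Schwartz kernel whose Fourier transform equals $1$ near $0$. Adding $F^*$ gives a smooth function $F_N$. If $\|F-F^*\|_{C^r(\Omega)}\le1$, then on $\Omega'$
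\begin{equation}\label{FN}
\begin{gathered}
\|F_N-F^*\|_{C^r}\le C\|F-F^*\|_{C^r(\Omega)},\qquad\|F_N\|_{C^{l+2}}\le C_lN^l\quad(l\ge0),\\
\|F_N-F\|_{C^i}\le CN^{i-r}\quad(i=0,1,2).
\end{gathered}
\end{equation}
If $F$ is smooth, then $\|F_N-F\|_{C^1(\Omega')}=O(N^{-\infty})$, with constants depending on $F$.

\subsection{Notions and Notations}

Given $F$ and a hull function $U$, define for $z=(x,\theta)\in\T^{n+1}$ and $q\in\R^n$
\[
G^0:=F(x,U,\nabla U),\qquad G^1:=U_\theta F_p(x,U,\nabla U),\qquad K(z,q):=\tfrac12\,q\cdot A(z,q)q,
\]
where
\[
A(z,q):=2U_\theta^2\int_0^1(1-t)F_{pp}(x,U,\nabla U+tU_\theta q)\,dt .
\]
Thus $a:=A(\cdot,0)=U_\theta^2F_{pp}(x,U,\nabla U)$. By the chain rule, the \emph{residual} $g:=U_\theta\cE_F(U)$ satisfies
\begin{equation}\label{res}
g=\nabla\cdot G^1-\partial_\theta G^0=\nabla\cdot(U_\theta F_p)-F_p\cdot\nabla U_\theta-F_uU_\theta .
\end{equation}
In particular $g$ has zero mean.

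\subsection{Some useful propositions}

\begin{proposition}\label{coord}
Let $v$ be locally Lipschitz, $z(x):=(x,\alpha\cdot x+v(x))$ and $u(x):=U(z(x))$.
\begin{itemize}
\item[(i)] $F(x,u,Du)=G^0(z)+G^1(z)\cdot Dv+K(z,Dv)$.
\item[(ii)] If $F,U,v$ are smooth, then
\[
U_\theta(z)E_F[u]=g(z)+\dv\big[K_q(z,Dv)\big]-K_\theta(z,Dv).
\]
\item[(iii)] If $g=0$, the integral of $G^0(z)+G^1(z)\cdot Dv$ is unchanged by compactly supported variations of $v$, and the functions $U(x,\alpha\cdot x+s)$, $s\in\R$, form a minimal foliation with rotation vector $\alpha$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $Du=\nabla U(z)+U_\theta(z)Dv$, item (i) is Taylor's formula. A variation $\varphi$ of $v$ produces, to first order, the variation $U_\theta(z)\varphi$ of $u$. Taking first variations in (i) and using \eqref{res} gives (ii).

For (iii), let $X(x,v):=\int_0^vG^1(x,\alpha\cdot x+s)\,ds$, a $C^1$ vector field. By \eqref{res},
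\[
\dv\big[X(x,v(x))\big]=G^0(z)-G^0(x,\alpha\cdot x)+G^1(z)\cdot Dv,
\]
which proves the first assertion. As $K\ge0=K(\cdot,0)$, constant functions $v$ correspond to minimal functions $u$. Their graphs form an invariant partition, because $U-\theta$ is periodic and $U_\theta>0$.
\end{proof}

By (H3), the symbol of $\nabla$ satisfies
\begin{equation}\label{symbol}
|k+j\alpha|\ge\min(1,\gamma)\,|\xi|^{-\tau},\qquad\xi=(k,j)\in\Z^{n+1}\setminus\{0\}.
\end{equation}
Hence, by Fourier series, every smooth $f$ with zero mean can be written as $f=\nabla\cdot G$ with $G$ smooth, and
\begin{equation}\label{small}
\|G\|_{H^l}\le C\|f\|_{H^{l+\tau}},\qquad\|f\|_{H^l}\le C\|\nabla f\|_{H^{l+\tau}}.
\end{equation}

The following rough estimate goes back to \cite{Ko,Mo2}. It is proved in Appendix A.

\begin{proposition}\label{rough}
Let $a$ be smooth and symmetric with $a\ge\lambda I$, $\lambda>0$, and let $f$ be smooth with zero mean. Then $\nabla\cdot(a\nabla\chi)=f$ has a unique smooth solution with zero mean. If $N\ge1$ and $\|a\|_l+\|f\|_l\le A_lN^l$ for all $l$, then
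\[
\|\chi\|_l\le C_lN^{l+c_0},\qquad l\ge0 .
\]
Here $c_0=c_0(n,\tau)$, and $C_l$ depends on $a,f$ only through $\lambda$ and $(A_i)_{i\ge0}$.
\end{proposition}

In particular there are smooth \emph{correctors} $\psi_1,\dots,\psi_n$ on $\T^{n+1}$ with
\begin{equation}\label{corr}
\nabla\cdot\big(a^*(e_i+\nabla\psi_i)\big)=0 .
\end{equation}
Define a constant matrix by $\bar ae_i:=\int_{\T^{n+1}}a^*(e_i+\nabla\psi_i)$. It is symmetric and positive definite, since $\bar a_{ij}=\int(e_i+\nabla\psi_i)\cdot a^*(e_j+\nabla\psi_j)$.

Finally we recall De Giorgi's theorem, in its scale-invariant form \cite[Chapter 7]{Gi}.

\begin{proposition}\label{DG}
Let $v\in C^1(\R^n)$ and $\Lambda,\sigma>0$. Suppose that $w=v$ and $w=-v$ satisfy
\begin{equation}\label{cacc}
\int_{B_s(y)\cap\{w>k\}}|Dw|^2\le\frac{\Lambda}{(t-s)^2}\int_{B_t(y)}(w-k)_+^2+\Lambda\sigma^2\,\big|B_t(y)\cap\{w>k\}\big|
\end{equation}
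for all $y\in\R^n$, $k\in\R$ and $0<s<t$. Then there are $C>0$ and $\beta\in(0,1)$, depending only on $n$ and $\Lambda$, such that for all $y$, $k$ and $0<\rho\le t$,
\[
\osc_{B_\rho(y)}v\le C\Big(\frac\rho t\Big)^\beta\Big[\Big(t^{-n}\int_{B_{2t}(y)}|v-k|^2\Big)^{1/2}+\sigma t\Big].
\]
\end{proposition}

\section{Proof of Main Result \ref{R1}}

\subsection{Proof of Main Proposition \ref{P1}}

The solution of the same equation with zero boundary values on $\partial B_\rho$ is bounded by $C(\rho\sup|G|+\rho^2\sup|g_0|)$, by \cite[Theorem 8.16]{GT} and scaling. After subtracting it, we may assume that $G=0$ and $g_0=0$.

By the interior gradient estimate for constant coefficients, there is $\vartheta\in(0,\frac14)$ such that
\begin{equation}\label{const}
\dv(\bar aDw)=0\ \text{ and }\ 0\le w\le1\ \text{ in }B_1\quad\Longrightarrow\quad\osc_{B_\vartheta}w\le\tfrac12\vartheta^{1-\eta}.
\end{equation}
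Suppose that no $\omega$ and $\rho_0$ work for this $\vartheta$. After rescaling we obtain $a_m\to a^*$ uniformly, $\rho_m\to\infty$, points $z_m$, and functions $w_m:B_1\to[0,1]$ with
\[
\dv(b_mDw_m)=0,\qquad b_m(y):=a_m^{z_m}(\rho_my),\qquad\osc_{B_\vartheta}w_m>\vartheta^{1-\eta}.
\]
By the De Giorgi--Nash and Caccioppoli estimates, along a subsequence $w_m\to w$ locally uniformly and weakly in $H^1_{\rm loc}$, and $b_mDw_m\rightharpoonup Y$ in $L^2_{\rm loc}$, with $\dv Y=0$.

For smooth $f$ on $\T^{n+1}$, the functions $f^{z_m}(\rho_m\cdot)$ converge weakly to the mean of $f$. Indeed, if $f-\int f=\nabla\cdot X$, the difference equals $\rho_m^{-1}\dv[X^{z_m}(\rho_m\cdot)]$. Therefore
\[
P_m:=(e_i+\nabla\psi_i)^{z_m}(\rho_m\cdot)\rightharpoonup e_i,\qquad
Z_m:=\big(a^*(e_i+\nabla\psi_i)\big)^{z_m}(\rho_m\cdot)\rightharpoonup\bar ae_i .
\]
The fields $P_m$ are gradients, and the fields $Z_m$ are divergence free by \eqref{corr}. By the div--curl lemma \cite{Mu}, in the sense of distributions,
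\[
b_mDw_m\cdot P_m\to Y\cdot e_i,\qquad Dw_m\cdot Z_m\to Dw\cdot\bar ae_i .
\]
The two limits agree, since $a_m$ is symmetric and $\|a_m-a^*\|_0\to0$. Hence $Y=\bar aDw$, and \eqref{const} applies to $w$. This contradicts $\osc_{B_\vartheta}w\ge\vartheta^{1-\eta}$. \qed

\subsection{Proof of Main Proposition \ref{P2}}

If $[g]_N=0$, then $g=0$. So we may assume that $[g]_N=1$. Apply $S_N$ to a nearly optimal decomposition of $g$. By \eqref{SN},
\[
S_Ng=\nabla\cdot G+g_0,\qquad\|G\|_l\le C_lN^l,\qquad\|g_0\|_l\le C_lN^{l-\tau}.
\]
Proposition \ref{rough}, applied to $N^{-1}S_Ng$, gives
\begin{equation}\label{crude}
\|\chi\|_l\le C_lN^{l+c_0+1},\qquad l\ge0 .
\end{equation}
Let $\Theta(\rho):=\sup_z\osc_{B_\rho}\chi^z$ and $R:=N^{\tau+2\eta}$. We improve \eqref{crude} in four steps.

\step1 For $1\le\rho\le R$,
\begin{equation}\label{decay}
\Theta(\rho)\le C(\rho/R)^{1-\eta}\big(\|\chi\|_0+N^{2\eta}R\big).
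\end{equation}
Indeed, $\dv(a^zD\chi^z)=\dv G^z+g_0^z$, and $\rho^2N^{-\tau}\le N^{2\eta}\rho$ for $\rho\le R$. Main Proposition \ref{P1} yields
\[
\Theta(\vartheta\rho)\le\vartheta^{1-\eta}\Theta(\rho)+CN^{2\eta}\rho,\qquad\rho_0\le\rho\le R .
\]
Iterating, as long as $\vartheta^{m-1}R\ge\rho_0$, we get
\[
\Theta(\vartheta^mR)\le\vartheta^{m(1-\eta)}\Big(\Theta(R)+CN^{2\eta}R\sum_{i\ge0}\vartheta^{i\eta}\Big).
\]
Since $\Theta$ is nondecreasing and $\Theta(R)\le2\|\chi\|_0$, this gives \eqref{decay}.

\step2 $\|\chi\|_0\le CN^{2\eta}R=CN^{\tau+4\eta}$.

Take $\rho:=N^{\tau+\eta}$ and a smooth probability density $\varphi$ with compact support in $B_1$. Let
\[
\bar\chi(z):=\int\varphi(y)\chi^z(\rho y)\,dy .
\]
This averaging multiplies the Fourier coefficient of $\chi$ at $\xi=(k,j)\neq0$ by the number $\int\varphi(y)e^{2\pi i\rho(k+j\alpha)\cdot y}dy$. By \eqref{symbol}, its modulus is at most $C_m\rho^{-m}|\xi|^{m\tau}$ for every $m$. As $\chi$ has zero mean, \eqref{crude} gives
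\[
\|\bar\chi\|_0\le C_m\rho^{-m}\|\chi\|_{\lceil m\tau\rceil+n+2}\le C_mN^{-m\eta+c_0+n+4}\le C
\]
for a fixed large $m$. Since $|\chi-\bar\chi|\le\Theta(\rho)$, Step 1 implies
\[
\|\chi\|_0\le C+CN^{-\eta(1-\eta)}\big(\|\chi\|_0+N^{2\eta}R\big).
\]
For large $N$, the term $\|\chi\|_0$ on the right is absorbed by the left side.

\step3 $\|\nabla\chi\|_0\le CN^{(\tau+3)\eta}$.

By Steps 1 and 2, $\Theta(1)\le CR^\eta N^{2\eta}\le CN^{(\tau+3)\eta}$. The coefficients $a^z$ are bounded in $C^\eta$ by \eqref{ahyp}. The interior Schauder estimate \cite[Theorem 8.32]{GT} therefore gives
\[
|\nabla\chi(z)|=|D\chi^z(0)|\le C\big(\Theta(1)+\|G^z\|_{C^\eta}+\|g_0\|_0\big).
\]
It remains to note that $\|G^z\|_{C^\eta}\le CN^\eta$.

\step4 Higher derivatives.

Given $l\ge1$, choose an integer $m\ge(c_0+2)l/\eta$. Apply the interpolation inequality $\|f\|_l\le C\|f\|_0^{1-l/m}\|f\|_m^{l/m}$ to $f=\chi$ and to $f=\nabla\chi$. In both cases \eqref{crude} gives $\|f\|_m^{l/m}\le CN^{l+\eta}$. With Steps 2 and 3, we obtain
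\[
\|\chi\|_l\le C_lN^{l+\tau+5\eta},\qquad\|\nabla\chi\|_l\le C_lN^{l+(\tau+4)\eta},
\]
as required. \qed

\subsection{Proof of Main Proposition \ref{P3}}

In this proof $X\lesssim Y$ means $X\le CN^{c\eta}Y$. Here $c$ depends only on $\tau$, while $C$ may also depend on $\eta$ and on the order of the derivatives involved. We take $\eta$ small in terms of $\tau$ and $\kappa$, in particular $\eta<\kappa$. Let $N':=N^{1+\eta}$. Let $a,A,K,g$ be associated with $F_N$ and $U$ as in Subsection 2.2, so that $g=g_N(U)$.

\step1 Bounds on the coefficients.

For small $\omega_1$, the function $U_\theta$ is bounded away from zero, $|\nabla U-\nabla U^*|\le\frac12$, and $\|a-a^*\|_0\le\omega$. The first derivatives of $U$ and $\nabla U$ are bounded. By Bernstein's inequality, their derivatives of order $l\ge1$ are bounded by $C_lN^{l-1}$. The chain rule and \eqref{FN} now give
\begin{equation}\label{coef}
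\|a\|_l+\|g\|_l\le C_lN^l,\qquad|A_\theta(z,q)|+|A_q(z,q)|\le CN\quad\text{for }|q|\le1/N .
\end{equation}
Moreover, $\nabla U_\theta$ is bounded and $(F_N)_{pp}$ is bounded in $C^\eta$. Hence $a^z$ is bounded in $C^\eta$, uniformly in $z$. Thus \eqref{ahyp} holds, also with $N'$ in place of $N$.

\step2 The correction.

By \eqref{SN} and \eqref{coef}, $\|g-S_{N'}g\|_0=O(N^{-\infty})$. We can also write
\begin{equation}\label{split}
S_{N'}g=\nabla\cdot G+g_0,\qquad\|G\|_1\lesssim N\eps,\qquad\|g_0\|_1\lesssim N^{1-\tau}\eps .
\end{equation}
Since $g$ has zero mean, there is a zero mean solution of
\begin{equation}\label{lin}
\nabla\cdot(a\nabla\chi)=-S_{N'}g .
\end{equation}
As $[g]_{N'}\lesssim\eps$, Main Proposition \ref{P2} gives
\begin{equation}\label{chi}
\|\chi\|_l\lesssim(N')^lN^\tau\eps,\qquad\|\nabla\chi\|_l\lesssim(N')^l\eps,\qquad l\ge0 .
\end{equation}
By the assumption on $\eps$, both norms are at most $C_l(N')^{l-1}N^{-\kappa/4}$ when $\eta$ is small. For large $N$, therefore, $|\chi_\theta|\le\frac12$ and $|\nabla\chi|\le1/N$. Set
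\[
\Phi(x,\theta):=(x,\theta+\chi(x,\theta)),\qquad\tilde U:=U\circ\Phi,\qquad U^+:=\theta+S_{N^+}(\tilde U-\theta).
\]
The chain rule gives $\|\tilde U-\theta\|_l\le C_l(N')^l$. Since $N^+=N^\eta N'$, \eqref{SN} implies
\begin{equation}\label{trunc}
\|U^+-\tilde U\|_2=O(N^{-\infty}).
\end{equation}
We have $\nabla\tilde U=(\nabla U)\circ\Phi+(U_\theta\circ\Phi)\nabla\chi$. The second derivatives of $U$ and $\nabla U$ are bounded by $CN$, so
\[
\|\tilde U-U\|_\nabla\le C\big(N\|\chi\|_0+\|\chi\|_1+N\|\nabla\chi\|_0+\|\nabla\chi\|_1\big)\lesssim N^{1+\tau}\eps .
\]
This proves the first estimate. It also shows that, for large $N$, both $\tilde U$ and $U^+$ are hull functions, and that the arguments of $F_N$ below stay in $\Omega'$.

\step3 The residual of $\tilde U$.

Apply Proposition \ref{coord}(ii) to $v(x)=s+\chi(x,\alpha\cdot x+s)$ for all $s\in\R$. We get
\[
(U_\theta\circ\Phi)\,\cE_{F_N}(\tilde U)=g\circ\Phi+\nabla\cdot\big[K_q(\Phi,\nabla\chi)\big]-K_\theta(\Phi,\nabla\chi).
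\]
Note that $(\nabla\cdot G)\circ\Phi=\nabla\cdot(G\circ\Phi)-(G_\theta\circ\Phi)\cdot\nabla\chi$. By \eqref{split} and \eqref{lin}, the right side above equals $\nabla\cdot P+P_0+O(N^{-\infty})$, where
\begin{align*}
P&:=G\circ\Phi-G+K_q(\Phi,\nabla\chi)-a\nabla\chi,\\
P_0&:=g_0\circ\Phi-g_0-(G_\theta\circ\Phi)\cdot\nabla\chi-K_\theta(\Phi,\nabla\chi).
\end{align*}
From \eqref{coef},
\[
|K_q(\Phi,\nabla\chi)-a\nabla\chi|\le CN(|\chi|+|\nabla\chi|)|\nabla\chi|,\qquad|K_\theta(\Phi,\nabla\chi)|\le CN|\nabla\chi|^2 .
\]
Together with \eqref{split} and \eqref{chi}, this yields
\[
\|P\|_0\lesssim N^{1+\tau}\eps^2,\qquad\|P_0\|_0\lesssim N\eps^2 .
\]
Since $\tilde U_\theta=(1+\chi_\theta)\,U_\theta\circ\Phi$,
\[
g_N(\tilde U)=\nabla\cdot\big((1+\chi_\theta)P\big)+(1+\chi_\theta)P_0-\nabla\chi_\theta\cdot P+O(N^{-\infty}).
\]
Here $\|\nabla\chi_\theta\cdot P\|_0\lesssim N\eps\cdot N^{1+\tau}\eps^2\le N\eps^2$. Therefore
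\begin{equation}\label{quad}
[g_N(\tilde U)]_{N^+}\lesssim N^{1+\tau}\eps^2+O(N^{-\infty}).
\end{equation}

\step4 Passing to $U^+$ and $F_{N^+}$.

By \eqref{trunc} and \eqref{FN}, $\|g_N(U^+)-g_N(\tilde U)\|_0=O(N^{-\infty})$. Let $W:=F_{N^+}-F_N$. By \eqref{res},
\[
g_{N^+}(U^+)-g_N(U^+)=\nabla\cdot(U^+_\theta W_p)-W_p\cdot\nabla U^+_\theta-W_uU^+_\theta .
\]
Since $U_\theta^+$ and $\nabla U^+_\theta$ are bounded, the norm $[\,\cdot\,]_{N^+}$ of this function is at most $C(N^+)^\tau\|W\|_{C^1(\Omega')}$. With \eqref{quad}, this gives the second estimate. \qed

\subsection{Completion of the proof}

Let $c':=c+2(1+\tau)$. Fix $\eta\le\frac18$ so small that Main Proposition \ref{P3} applies and $c'\eta\le\kappa/8$. For a large $N_0$, put
\[
N_{m+1}:=N_m^{1+2\eta}\le N_m^{5/4},\qquad U_0:=\theta+S_{N_0}(U^*-\theta).
\]
We define $U_{m+1}:=U_m^+$ inductively, and claim that
\begin{equation}\label{ind}
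\|U_m-U^*\|_\nabla\le\omega_1,\qquad d_m:=N_m^{1+\tau}[g_{N_m}(U_m)]_{N_m}\le N_m^{-\kappa/2}.
\end{equation}
Both $\|U_0-U^*\|_\nabla$ and $\|\cE_{F^*}(U_0)\|_0$ are $O(N_0^{-\infty})$. So \eqref{ind} holds for $m=0$ if $N_0$ is large and $\eps_0\le\omega_1$ is then chosen small in terms of $N_0$.

Suppose that \eqref{ind} holds up to $m$. Main Proposition \ref{P3} gives
\begin{align}
\|U_{m+1}-U_m\|_\nabla&\le CN_m^{\kappa/8}d_m+O(N_m^{-\infty}),\label{inc}\\
d_{m+1}&\le CN_m^{\kappa/8}\big(d_m^2+N_m^{1+2\tau}\|F_{N_{m+1}}-F_{N_m}\|_{C^1(\Omega')}\big)+O(N_m^{-\infty}).\label{rec}
\end{align}
By \eqref{FN}, the second term in parentheses is at most $CN_m^{2+2\tau-r}=CN_m^{-\kappa}$. Hence, for large $N_0$,
\[
d_{m+1}\le CN_m^{-7\kappa/8}\le N_m^{-5\kappa/8}\le N_{m+1}^{-\kappa/2}.
\]
By \eqref{inc},
\begin{equation}\label{sum}
\|U_{m+1}-U^*\|_\nabla\le C\sum_{i\ge0}N_i^{-3\kappa/8},
\end{equation}
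and the right side tends to zero as $N_0\to\infty$. This closes the induction.

By \eqref{inc}, $U_m$ converges in $\|\cdot\|_\nabla$ to a hull function $U$. Since $F_{N_m}\to F$ in $C^2(\Omega')$, the functions $g_{N_m}(U_m)$ converge uniformly to $U_\theta\cE_F(U)$. By \eqref{ind}, they converge to zero as distributions. Thus $\cE_F(U)=0$, and item (1) follows from Proposition \ref{coord}(iii). Item (2) follows from \eqref{sum}.

Finally, let $F$ be smooth. The term in \eqref{rec} that involves $F$ is then $O(N_m^{-\infty})$, and \eqref{ind} gives
\[
d_{m+1}\le CN_m^{-\kappa/8}d_m^{3/2}+O(N_m^{-\infty}).
\]
If $d_m\le N_m^{-b}$ for all large $m$, it follows that $d_{m+1}\le N_m^{-3b/2}\le N_{m+1}^{-6b/5}$ for all large $m$. Starting from $b=\kappa/2$, we conclude that $d_m=O(N_m^{-\infty})$. By \eqref{inc} and Bernstein's inequality, $\|U_{m+1}-U_m\|_l=O(N_m^{-\infty})$ for every $l$. This proves item (3). \qed

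\section{Proof of Main Result \ref{R2}}

In this section $K$ is associated with $F^*$ and $U^*$, whose residual vanishes. Constants may also depend on $L$.

\subsection{Proof of Main Proposition \ref{P4}}

Let $v$ be a leaf. It is bounded, since $u-\alpha\cdot x$ and $U^*-\theta$ are bounded. By Proposition \ref{coord}, it minimizes $\int(K+VJ)$ under compactly supported Lipschitz variations.

\step1 Every leaf satisfies \eqref{cacc}, with $\Lambda$ depending only on $F^*,U^*,\alpha,L$.

We follow \cite{GG}. By (H1), $K(z,q)\le C|q|^2$ and $|VJ|\le C\sigma^2(1+|q|^2)$ for all $q$. Along the leaf we have $K\ge c_1|Dv|^2$ with $c_1>0$. Indeed, $F^*_{pp}$ is evaluated there on the segment joining $\nabla U^*$ to $Du$, where it is uniformly positive definite by the assumption on $L$. For small $\sigma_0$ we thus have
\[
K+VJ\ge\tfrac12c_1|Dv|^2-C\sigma^2\ \text{ along the leaf},\qquad K+VJ\le C|q|^2+C\sigma^2\ \text{ everywhere}.
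\]
Let $\Sigma_t:=B_t(y)\cap\{v>k\}$. Take a cutoff $0\le\zeta\le1$, supported in $B_t(y)$ and equal to $1$ on $B_s(y)$, with $|D\zeta|\le2/(t-s)$. Comparing $v$ with $v-\zeta(v-k)_+$ gives
\[
\int_{\Sigma_s}|Dv|^2\le C\int_{\Sigma_t\setminus\Sigma_s}|Dv|^2+\frac C{(t-s)^2}\int_{\Sigma_t}(v-k)^2+C\sigma^2|\Sigma_t| .
\]
Add $C\int_{\Sigma_s}|Dv|^2$ to both sides and divide by $C+1$. The integral $\int_{\Sigma_t}|Dv|^2$ then appears on the right with a factor smaller than $1$, and the iteration lemma \cite[Lemma 6.1]{Gi} removes it. This is \eqref{cacc} for $v$. For $-v$, compare with $v+\zeta(k-v)_+$.

\step2 Given a leaf $v$ and $t>0$, there is $y\in\R^n$ with $\osc_{B_t(y)}v\le C\sigma t$.

Apply \eqref{cacc} with $k=\inf v-1$ and radii $T$ and $2T$. Since $v$ is bounded,
\[
\limsup_{T\to\infty}T^{-n}\int_{B_T}|Dv|^2\le C\sigma^2 .
\]
By Fubini's theorem, there is $y$ with $t^{-n}\int_{B_{2t}(y)}|Dv|^2\le C\sigma^2$. Poincar\'e's inequality and Proposition \ref{DG}, with $\rho=t$, give the claim.

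\step3 There is $C_1$ such that, for each $s\in\R$, some leaf $v'$ satisfies $|v'-s|\le C_1M\delta$ on $B_{2R}$.

Take $v$ and $y$ as in Step 2, with $t=(M+2)R$. Choose $(k,\ell)\in\Gamma$ with $(y,v(y)-s)\in(k,\ell)+MQ$. By invariance, $v'(x):=v(x+k)-\ell$ is a leaf. For $x\in B_{2R}$ we have $x+k\in B_t(y)$, and so
\[
|v'(x)-s|\le|v(x+k)-v(y)|+|v(y)-s-\ell|\le C\sigma t+M\delta\le C_1M\delta .
\]

\medskip
Now let $w$ be any leaf. Apply Step 3 with $s=w(0)\pm2C_1M\delta$. Distinct leaves do not meet, so $w$ lies between the two resulting leaves. Hence $|w-w(0)|\le3C_1M\delta$ on $B_{2R}$. Proposition \ref{DG}, with $y=0$ and $t=R$, finishes the proof. \qed

\subsection{Proof of Main Proposition \ref{P5}}

Let $P(x):=\delta|x|^2/(20\rho^2)$, $z_P(x):=(x,\alpha\cdot x+P(x))$ and $\mu:=\delta/\rho^2$. On $\overline B_{2\rho}$,
\[
|DP|\le\delta/\rho,\qquad(\delta/\rho)^2\le\mu,\qquad|D^2P|\le C\mu,\qquad D^3P=0 .
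\]
With the correctors from \eqref{corr}, define
\[
b:=P+\sum_i\psi_i(z_P)\,\partial_iP .
\]
Then $b(0)=0$, and the first two estimates are immediate. For smooth periodic $f$,
\begin{equation}\label{chain}
D[f(z_P)]=(\nabla f)(z_P)+f_\theta(z_P)DP .
\end{equation}
Hence $b-P$ and $Db$ are $O(\delta/\rho)$ in $C^1$, and
\[
Db=\sum_i(e_i+\nabla\psi_i)(z_P)\,\partial_iP+O(\mu)\quad\text{in }C^1 .
\]
Let $z_b:=(x,\alpha\cdot x+b)$. The smooth function $(z,s,q)\mapsto K_q(z+(0,s),q)-a^*(z)q$ vanishes to second order on $\{s=0,\ q=0\}$. Evaluating it at $(z_P,b-P,Db)$, we find
\[
K_q(z_b,Db)=\sum_i\big[a^*(e_i+\nabla\psi_i)\big](z_P)\,\partial_iP+O(\mu)\quad\text{in }C^1 .
\]
By \eqref{corr} and \eqref{chain}, the divergence of the right side is $O(\mu)$. Also $K_\theta(z_b,Db)=O(|Db|^2)=O(\mu)$. Proposition \ref{coord}(ii) now gives $|E_{F^*}[\hat b]|\le C\mu$. \qed

\subsection{Completion of the proof}

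\step1 Choice of scales.

Let $\beta$ be given by Main Proposition \ref{P4}. Since $n(r-2)<2$, we can fix $\eps\in(0,\beta/4)$ with
\begin{equation}\label{expo}
(n+\eps)(r-2)-2+5r\eps/\beta<0 .
\end{equation}
Take $R$ large as in (N), and set
\[
\delta:=R^{-n-\eps},\qquad\sigma:=\delta/R,\qquad\rho:=R^{1-2\eps/\beta},\qquad h:=\delta R^{-5\eps/\beta}.
\]
By (N), $Q\cap\Gamma=\{0\}$. So the successive minima of $Q$ with respect to $\Gamma$ are all at least $1$. The volume of $Q$ is a constant multiple of $R^{-\eps}$. By Minkowski's second theorem \cite{Ca}, the product of the minima is at most $CR^\eps$, and hence so is the largest one. Thus $CR^\eps Q$ contains $n+1$ independent vectors of $\Gamma$. Consequently
\begin{equation}\label{cover}
\Gamma+MQ=\R^{n+1}\qquad\text{with }1\le M\le CR^\eps .
\end{equation}

\step2 The perturbation.

Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Fix $f\in C_c^\infty((-1,1))$ with $|f|\le1$, $f(0)=0$ and $f'(0)=1$. With $b$ from Main Proposition \ref{P5}, let
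\[
V_0(x,v):=\sigma^2\,\zeta(x/\rho)\,f\Big(\frac{v-b(x)}h\Big).
\]
On its support, $|x|\le2\rho$ and $|v|\le\delta/5+C\delta/\rho+h$. For large $R$ the support therefore lies in $\frac12Q$, whose $\Gamma$-translates are disjoint. Let $V$ be the sum of the $\Gamma$-translates of $V_0$. Through \eqref{straight}, it is a smooth function of $(x,u)\in\T^{n+1}$, and $\|V\|_0\le\sigma^2$.

The derivatives of $b$, and those of $v$ as a function of $(x,u)$, are bounded independently of $R$. Hence $\|V\|_l\le C_l\sigma^2h^{-l}$ for all integers $l\ge0$. By interpolation,
\[
\|V\|_{C^r}\le C\sigma^2h^{-r}=CR^{(n+\eps)(r-2)-2+5r\eps/\beta},
\]
which tends to zero as $R\to\infty$ by \eqref{expo}.

Let $F=F^*+VJ$. It is an integrand for large $R$. Along the graph of $\hat b$ over $B_\rho$ we have $V=0$ and
\[
U^*_\theta\,V_u=\sigma^2/h=R^{\eps/\beta}\,\delta/\rho^2 .
\]
Since $D\hat b$ is bounded, $J$ is bounded below by a positive constant along this graph. By Main Proposition \ref{P5}, for some $c_2>0$ and all large $R$,
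\begin{equation}\label{super}
E_F[\hat b]=E_{F^*}[\hat b]-V_uJ\le\big(C-c_2R^{\eps/\beta}\big)\frac\delta{\rho^2}<0\qquad\text{in }B_\rho .
\end{equation}

\step3 There is no foliation.

Suppose that $F$ has a minimal foliation with rotation vector $\alpha$ and $|Du|\le L$. Let $v_s$ be the leaf with $v_s(0)=s$. By Main Proposition \ref{P4} and \eqref{cover}, for large $R$ and all $s$,
\begin{equation}\label{flat}
\osc_{B_\rho}v_s\le CR^{\eps}\delta R^{-2\eps}\le\frac\delta{100},\qquad\text{while}\qquad b\ge\frac\delta{40}\ \text{ on }\partial B_\rho .
\end{equation}
For each $x$, the map $s\mapsto v_s(x)$ is an increasing bijection of $\R$, hence continuous. By Dini's theorem, the function $s\mapsto\max_{\overline B_\rho}(v_s-b)$ is continuous. It is nonnegative at $s=0$ and, by \eqref{flat}, negative for very negative $s$. So it vanishes at some $s\le0$. By \eqref{flat} again, the maximum is then attained at an interior point $x_0\in B_\rho$.

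Let $u$ be this leaf in the original coordinates. At $x_0$ we have $u=\hat b$, $Du=D\hat b$ and $D^2u\le D^2\hat b$. Since $F_{pp}$ is positive definite,
\[
0=E_F[u](x_0)\le E_F[\hat b](x_0).
\]
This contradicts \eqref{super}, and Main Result \ref{R2} is proved. \qed

\subsection{Proof of Corollary \ref{cor}}

If $r>2+\frac2n$, then $\alpha$ satisfies (H3) for some $\tau$ with $r>2+2\tau$. By Khintchine's transference principle \cite[Chapter V]{Ca}, a vector of Roth type also satisfies
\[
\dist(k\cdot\alpha,\Z)\ge c_\eps|k|^{-n-\eps/2},\qquad k\in\Z^n\setminus\{0\},
\]
for every $\eps>0$, with $c_\eps>0$. Hence (N) holds. Item (1) follows from Main Result \ref{R1} and from Main Result \ref{R2}(1) with $L=\infty$.

For a metric $\mathsf g$ on $\T^{n+1}$, the area of a graph is given by the integrand
\[
F^{\mathsf g}(x,u,p)=\sqrt{\det\mathsf g}\;\big|(-p,1)\big|_{\mathsf g^{-1}} .
\]
For the Euclidean metric this is $F^*=\sqrt{1+|p|^2}$. It satisfies (H1), and (H2) with $U^*=\theta$. If $\mathsf g$ is $C^r$-close to the Euclidean metric, then $F^{\mathsf g}$ is close to $F^*$ in $C^r(\Omega)$. The first half of item (2) thus follows from Main Result \ref{R1}(1) and (2). Multiplying the Euclidean metric by $(1+V)^{2/n}$ turns the integrand into $(1+V)F^*$, so the second half follows from Main Result \ref{R2}(2). \qed

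\appendix
\section{Energy estimates for the linear equation}

We prove Proposition \ref{rough}. Let $d:=\lceil\tau\rceil$. By \eqref{small}, $f=\nabla\cdot G$ with $\|G\|_{H^l}\le C_lN^{l+d}$. For $\nu>0$ the equation
\[
\nabla\cdot(a\nabla\chi_\nu)+\nu\Delta_{x,\theta}\,\chi_\nu=\nabla\cdot G
\]
is elliptic on $\T^{n+1}$, and has a smooth solution with zero mean. Apply a partial derivative of order at most $l$, multiply by the same derivative of $\chi_\nu$, and integrate by parts. The term containing $\nu$ has a favorable sign, and Leibniz's rule gives
\[
\|\nabla\chi_\nu\|_{H^l}\le C_l\Big(\|G\|_{H^l}+\sum_{i<l}N^{l-i}\|\nabla\chi_\nu\|_{H^i}\Big).
\]
By induction, $\|\nabla\chi_\nu\|_{H^l}\le C_lN^{l+d}$, uniformly in $\nu$. Then \eqref{small} and Sobolev's inequality give
\[
\|\chi_\nu\|_l\le C_lN^{l+2d+n+1}.
\]
A subsequence converges in $C^\infty$, as $\nu\to0$, to a solution with the required bounds, and we may take $c_0=2d+n+1$. If $f=0$, the energy identity gives $\nabla\chi=0$, and then $\chi=0$ by \eqref{small}. This proves uniqueness. \qed

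\end{document}
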